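\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\Z{\mathcal{Z}}
\def\fX{\mathfrak{X}}
\def\fY{\mathfrak{Y}}
\def\fV{\mathfrak{V}}
\def\fW{\mathfrak{W}}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}

\title[Root discriminants and Belyi maps]{Root discriminants of fields of moduli\\ of Belyi maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

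\begin{document}

\begin{abstract}
A Belyi map is a finite cover of the projective line which is branched over at most three points. It is described by a finite combinatorial object, its dessin d'enfant, and it determines a number field, its field of moduli. We study how large the discriminant of this field can be in terms of the degree of the map. We show that the number field generated by the fields of moduli of all Belyi maps of degree at most $d$ has root discriminant $e^{(1+o(1))d}$. This gives a lower bound for the Belyi degree of a number field, which we show to be asymptotically optimal up to a factor of $4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a smooth connected projective curve over $\overline{\QQ}$. A \emph{Belyi map} on $Y$ is a finite morphism $f\colon Y\to\PP^1$ which is \'etale over $U=\PP^1\setminus\{0,1,\infty\}$. The group $\Gal(\overline\QQ/\QQ)$ acts on the finite set of isomorphism classes of Belyi maps of a given degree, and the fixed field of the stabiliser of $f$ is the \emph{field of moduli} $M(f)$. It is a long-standing problem to control the ramification of $M(f)$ by the combinatorial data of $f$.

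Beckmann \cite{Be} proved that a prime $p$ which does not divide the order of the monodromy group $G$ of $f$ is unramified in $M(f)$. Wewers \cite{We} proved that $p$ is at most tamely ramified if $p^2\nmid|G|$. Obus \cite{O1,O2} bounded the wild ramification for two classes of groups with cyclic Sylow $p$-subgroups. For a typical Belyi map of degree $d$ the group $G$ is alternating or symmetric, and these results say nothing about the primes $p\le d/2$.

In this paper we ask how large the discriminant of $M(f)$ can be when only the degree of $f$ is known. The \emph{root discriminant} of a number field $F$ is $\rd(F)=|\disc(F)|^{1/[F:\QQ]}$. It does not decrease when $F$ is enlarged. Let $M_d$ be the compositum of the fields $M(f)$ with $\deg(f)\le d$. This is a finite Galois extension of $\QQ$. Set $\Lambda(d)=\lcm(1,2,\dots,d)$.

There are at most $d\cdot d!$ Belyi maps of degree $d$. Beckmann's theorem and Hensel's bound for the different therefore give $\log\rd(M(f))=O(d^2)$. Our main result replaces this by a linear bound, and shows that for $M_d$ the new bound is asymptotically an equality.

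\begin{thm}\label{thm_rd}
For every $d\ge2$,
\[
\rd(M_d)\ \le\ \Lambda(d)\cdot\prod_{p\le d}p^{1/(p-1)}.
\]
Furthermore, $\log\rd(M_d)=\log\Lambda(d)+O(\sqrt d)$. In particular,
\[
\lim_{d\to\infty}\rd(M_d)^{1/d}=e.
\]
\end{thm}

The upper bound rests on the following local estimate.

\begin{thm}\label{thm_local}
Let $p\le d$ be a prime, and define $n$ by $p^n\le d<p^{n+1}$. The ramification groups of $M_d/\QQ$ above $p$, in the upper numbering, are trivial in all indices
\[
u>n-1+\frac1{p-1}.
\]
\end{thm}

It is essential here that $n$ is determined by the degree. The exponent of $p$ in the order of the monodromy group can be as large as $v_p(d!)$, and an estimate in terms of that exponent would only give $\log\rd(M_d)=O(d\log d)$.

The inequality in Theorem \ref{thm_local} has the shape of Fontaine's bound for finite flat group schemes \cite{Fo}, and Lemma \ref{lem_lifting} below adapts his divided power argument. We prove the theorem by joining $f$ to its Galois conjugate in a family of Belyi maps over a $p$-adic disc. The description of ramification groups by such discs goes back to Krasner and Deligne \cite{De}, and is the basis of the theory of Abbes and Saito \cite{AS}. As in the work of Raynaud \cite{Ra}, Wewers and Obus, we use a semistable model of $f$, but we do not need to determine its special fibre.

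Our remaining results concern individual fields. Zapponi \cite{Z2} defined the \emph{Belyi degree} $\deg_B(F)$ of a number field $F$ to be the least degree of a Belyi map with field of moduli $F$. He observed that $\deg_B(F)$ is at least the largest prime which ramifies in $F$. That bound does not detect the depth of the ramification. Theorem \ref{thm_rd} gives one that does, and its order of magnitude is the correct one.

\begin{thm}\label{thm_belyi_degree}
As $F$ ranges over all number fields,
\[
1\ \le\ \liminf_{\rd(F)\to\infty}\ \frac{\deg_B(F)}{\log\rd(F)}\ \le\ 4.
\]
\end{thm}

We have not determined the exact value of this limit inferior. For a field which is deeply ramified at one prime, Theorem \ref{thm_local} gives much more. In the next example the bound of \cite{Z2} is $p$.

\begin{prop}\label{prop_cyclotomic}
Let $p$ be an odd prime and let $n\ge2$. Then
\[
p^n\le\deg_B(\QQ(\zeta_{p^n}))\le2p^n.
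\]
\end{prop}

The following notation is used in the local arguments.
\begin{itemize}
\item $p$ is a prime, $k=\overline{\mathbb F}_p$, $W$ is the ring of Witt vectors of $k$, and $K=W[1/p]$.
\item $v$ is the valuation on $\overline K$ with $v(p)=1$. We fix an embedding $\overline\QQ\subseteq\overline K$.
\item $L$ is a finite Galois extension of $K$, with ring of integers $\OO_L$ and uniformiser $\pi$.
\item $E(t)\in W[t]$ is the minimal polynomial of $\pi$, so that $\OO_L=W[t]/(E)$.
\item $R=\OO_L\langle s\rangle$ is the $p$-adic completion of $\OO_L[s]$.
\end{itemize}

Section \ref{sec_recollections} collects the facts we need on ramification groups and semistable curves. In Section \ref{sec_derivative} we bound the derivative of a Belyi map on a semistable model and prove a lifting lemma. Section \ref{sec_family} contains the construction of the family and the proof of Theorem \ref{thm_local} (Theorem \ref{thm_local_in_sec}). Theorem \ref{thm_rd} is proved in Section \ref{sec_rd} (Theorem \ref{thm_rd_in_sec}). Theorem \ref{thm_belyi_degree} and Proposition \ref{prop_cyclotomic} are proved in Section \ref{sec_belyi_degree} (Theorem \ref{thm_belyi_degree_in_sec} and Proposition \ref{prop_cyclotomic_in_sec}).

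\section{Recollections of ramification groups and semistable curves}\label{sec_recollections}

The material in this section is standard. Our references are \cite{Se} for ramification groups, \cite{Li} for semistable curves and \cite{K1} for log structures.

\subsection{Ramification groups}

The extension $L/K$ is totally ramified. Let $\Gamma$ be its Galois group, so that $v(\pi)=1/|\Gamma|$. For $\tau\in\Gamma$ set $i(\tau)=v(\tau\pi-\pi)/v(\pi)$, with $i(1)=\infty$. The ramification groups are $\Gamma_m=\{\tau: i(\tau)\ge m+1\}$ and $\Gamma^{\varphi(m)}=\Gamma_m$, where by \cite[Ch.~IV, \S3, Lemma 3]{Se}
\begin{equation}\label{eq_herbrand}
\varphi(m)+1=\frac1{|\Gamma|}\sum_{\tau\in\Gamma}\min\{i(\tau),m+1\}.
\end{equation}
The upper numbering is compatible with quotients \cite[Ch.~IV, Prop.~14]{Se}, and so it defines subgroups $\Gal(\overline K/K)^u$. After a change of variable, the formula for the different in \cite[Ch.~IV, Prop.~4]{Se} reads
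\begin{equation}\label{eq_different}
v(\mathfrak D_{L/K})=\int_{-1}^\infty\Big(1-\frac1{|\Gamma^u|}\Big)\,du.
\end{equation}
If $M/\QQ$ is a finite Galois extension, then for $u\ge0$ its ramification groups at the chosen prime above $p$ are those of $MK/K$. The exponent of $p$ in $\rd(M)$ is $v(\mathfrak D_{MK/K})$.

\subsection{Log curves}

\begin{defn}\label{def_log_curve}
Let $A$ be a ring and let $t\in A$. Give $\Spec A$ the log structure with chart $\mathbb N\to A$, $1\mapsto t$. By a \emph{log curve} over $(A,t)$ we mean a fine log scheme over $\Spec A$, separated and of finite type, which \'etale locally admits a strict \'etale morphism to one of the following.
\begin{enumerate}[(a)]
\item $\Spec A[x]$, with the log structure generated by $t$.
\item $\Spec A[x]$, with the log structure generated by $t$ and $x$.
\item $\Spec A[x,y]/(xy-t^b)$, where $b\ge1$, with the log structure given by the monoid on $x,y,t$ with the relation $xy=t^b$.
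\end{enumerate}
The loci $x=0$ in the charts of type (b) form the \emph{marked divisor}, which is \'etale over $A$.
\end{defn}

A log curve $C$ is flat and log smooth over $A$ \cite[3.5]{K1}, and its sheaf $\omega_C$ of relative log differentials is invertible. We shall use the following facts about extension across a strict square-zero thickening of the base \cite[3.9--3.14]{K1}.
\begin{enumerate}[(L1)]
\item An affine log curve has a log smooth lifting, which is unique up to isomorphism. In particular, a log smooth lifting of any log curve is again a log curve.
\item The obstruction to lifting an arbitrary log curve lies in the second cohomology group of a quasi-coherent sheaf on it.
\item If $C'$ is affine, then a morphism of log curves $C'\to C$ extends to any given liftings of $C'$ and $C$.
\end{enumerate}

Let $C$ be a semistable curve over $\OO_L$ with smooth generic fibre, equipped with disjoint sections through its smooth locus. It is a log curve over $(\OO_L,\pi)$ whose marked divisor is the union of the sections. Its log structure is the sheaf of functions which are invertible away from the special fibre and the sections \cite[Thm.~11.6]{K2}.

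\begin{prop}\label{prop_model}
Let $f\colon Y\to\PP^1$ be a Belyi map over $\overline K$. There are a finite Galois extension $L/K$ and a finite morphism $\Y\to\X$ of projective log curves over $(\OO_L,\pi)$ with geometric generic fibre $f$. The marked divisor of $\X$ consists of three sections extending $0,1,\infty$, and that of $\Y$ consists of sections extending the points of $f^{-1}\{0,1,\infty\}$.
\end{prop}

\begin{proof}
Let $Z\to\PP^1$ be the Galois closure of $f$, with group $G$, and write $Y=Z/H$. Mark the points of $Z$ above $0,1,\infty$. By the stable reduction theorem \cite{DM,Kn} we may choose $L$ so that all these data are defined over $L$ and the marked curve $Z$ has a stable model $\Z$ over $\OO_L$. The action of $G$ extends to $\Z$ by uniqueness of this model.

Set $\Y=\Z/H$ and $\X=\Z/G$. A quotient of a projective semistable curve over $\OO_L$ by a finite group is semistable, and smooth points have smooth images (\cite[Appendice]{Ra}, \cite[Prop.~10.3.48]{Li}). The marked sections of $\Z$ are disjoint and are permuted by $G$. So the images of two of them in either quotient are equal or disjoint. The description of the log structures given above shows that $\Y\to\X$ is a morphism of log curves.
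\end{proof}

We call $\Y\to\X$ a \emph{model} of $f$.

\subsection{Families of covers}

Two Belyi maps over $\overline\QQ$ are isomorphic if and only if their restrictions to $U$ are isomorphic over $\overline K$. More generally, covers of $U$ do not vary in families in characteristic zero.

\begin{lem}\label{lem_constant}
Let $T$ be an integral affine $L$-scheme and let $t_0,t_1\in T(L)$. The fibres at $t_0$ and $t_1$ of a finite \'etale cover of $U\times T$ are isomorphic covers of $U_{\overline K}$.
\end{lem}

\begin{proof}
The cover is defined over a finitely generated $L$-subalgebra of $\OO(T)$, so we may assume that $T$ is of finite type. It is connected and has a rational point, so $T_{\overline K}$ is connected. Over $\overline K$ the K\"unneth formula $\pi_1(U\times T)\cong\pi_1(U)\times\pi_1(T)$ holds \cite[Exp.~XIII, Prop.~4.6]{SGA1}. Hence the two homomorphisms $\pi_1(U)\to\pi_1(U\times T)$ defined by $t_0$ and $t_1$ agree up to conjugation.
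\end{proof}

\section{The derivative of a cover}\label{sec_derivative}

Let $g\colon C'\to C$ be a morphism of log curves, or of formal log curves. In local bases, the map $g^*\omega_C\to\omega_{C'}$ is multiplication by a function $J(g)$. We call it the \emph{derivative} of $g$. It is well defined up to a unit. Away from the nodes and the marked divisors of $C$ and $C'$ it is the usual derivative in local coordinates.

The degree of a Belyi map enters our argument only through the next lemma. For the different of a cover of $p$-adic curves in general, see \cite{CTT}.

\begin{lem}\label{lem_derivative}
Let $f\colon\Y\to\X$ be a model of a Belyi map of degree less than $p^{n+1}$. Then the following hold.
\begin{enumerate}[\rm(i)]
\item $J(f)$ divides $p^n$ everywhere on $\Y$.
\item Near a smooth point of the special fibre, $J(f)$ is the product of a unit and a power of $\pi$.
\end{enumerate}
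\end{lem}

\begin{proof}
On the generic fibre $f$ is tamely ramified, and the marked points of $Y$ are exactly the points above $0,1,\infty$. So $J(f)$ is a unit there, and its divisor is supported on the special fibre. Near a smooth point of the special fibre, $\Y$ is regular and the special fibre is the prime divisor $\pi=0$. This proves (ii).

Since $\Y$ is normal, it suffices to check (i) at the generic point $\xi$ of a component of $\Y_k$. Let $A\subseteq B$ be the completed local rings at $f(\xi)$ and $\xi$. Both are discrete valuation rings with uniformiser $\pi$, and $B$ is free over $A$ of some rank $m<p^{n+1}$.

The residue field of $A$ is a function field in one variable over $k$. It has degree $p$ over its subfield of $p$-th powers, so all its finite extensions are simple. By Nakayama's lemma $B=A[z]$ for some $z$. If $P$ is the minimal polynomial of $z$, then
\[
B/(J(f))\cong\Omega_{B/A}\cong B/(P'(z)).
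\]
Thus $J(f)$ generates the different of $B/A$, by \cite[Ch.~III, \S6]{Se}. Write this ideal as $(\pi^c)$. The trace maps the inverse different into $A$, so
\[
m\pi^{-c}=\Tr_{B/A}(\pi^{-c})\in A.
\]
Therefore $v(\pi^c)\le v(m)\le n$.
\end{proof}

The following lemma corrects an approximate map of covers to an exact one. Compare \cite[Prop.~1.7]{Fo}.

\begin{lem}\label{lem_lifting}
Let $R_0$ be either $\OO_L$ or $R$. Let $g\colon\fW\to\fV$ and $g'\colon\fW'\to\fV$ be morphisms of smooth $p$-adic formal curves over $R_0$. Assume that, locally on $\fW$, the derivative of $g$ is the product of a unit and an element of $\OO_L$ which divides $p^n$. Let $0\neq\lambda\in\OO_L$ satisfy $v(\lambda)>1/(p-1)$.

Suppose that $\bar\alpha$ is a $\fV$-morphism from $\fW'$ to $\fW$ defined modulo $p^n\lambda$. Then there is a unique $\fV$-morphism $\alpha\colon\fW'\to\fW$ with $\alpha\equiv\bar\alpha\pmod\lambda$.
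\end{lem}

\begin{proof}
Because uniqueness is part of the claim, we may work locally. So let $\fV=\Spf A$, $\fW=\Spf B$ and $\fW'=\Spf B'$, with \'etale coordinates $x\in A$ and $y\in B$. Write $\partial=d/dy$. We may assume that $\partial(g^*x)=\delta\eta$, where $\eta\in B^\times$ and $\delta\in\OO_L$ divides $p^n$.

By smoothness $\bar\alpha$ lifts to a homomorphism of $R_0$-algebras $\alpha_0\colon B\to B'$. Since $v(j!)\le(j-1)/(p-1)$, the elements $\lambda^{j-1}/j!$ with $j\ge2$ have positive valuation and tend to zero. For $z\in B'$, Taylor's formula
\[
\alpha_z(b)=\sum_{j\ge0}\frac{\lambda^j}{j!}\,\alpha_0(\partial^jb)\,z^j
\]
therefore defines a homomorphism of $R_0$-algebras $B\to B'$. It is congruent to $\alpha_0$ modulo $\lambda$, and it sends $y$ to $\alpha_0(y)+\lambda z$. As $y$ is an \'etale coordinate and $B'$ is $p$-torsion free, every homomorphism congruent to $\alpha_0$ modulo $\lambda$ is equal to $\alpha_z$ for a unique $z$.

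The maps $\alpha_zg^*$ and $g'^*$ agree modulo $\lambda$, and $x$ is an \'etale coordinate. So they are equal if and only if they agree on $x$. Now $\partial^j(g^*x)=\delta\,\partial^{j-1}\eta$ for all $j\ge1$. After division by $\delta\lambda$ the condition becomes
\[
\frac{g'^*x-\alpha_0(g^*x)}{\delta\lambda}
=\alpha_0(\eta)\,z+\sum_{j\ge2}\frac{\lambda^{j-1}}{j!}\,\alpha_0(\partial^{j-1}\eta)\,z^j .
\]
The left hand side lies in $B'$, because its numerator is divisible by $p^n\lambda$. On the right, the coefficient of $z$ is a unit, and the other coefficients lie in $\pi B'$ and tend to zero. By the contraction principle there is exactly one solution $z\in B'$.
\end{proof}

\section{Joining a Belyi map to its conjugate}\label{sec_family}

This section is devoted to Theorem \ref{thm_local}. Most of the work is in the following construction.

\begin{prop}\label{prop_family}
Let $n\ge1$, and let $\Y\to\X$ be a model over $\OO_L$ of a Belyi map $f$ of degree less than $p^{n+1}$. Let $\sigma\in\Gal(L/K)^u$, where $u>n-1+1/(p-1)$. Set $T=\Spec R[1/p]$. Then there is a finite \'etale cover of $U\times T$ whose fibres at $s=0$ and $s=1$ are the restrictions to $U$ of $f$ and $f^\sigma$.
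\end{prop}

\begin{proof}
We may assume that $\sigma\ne1$.

\medskip\noindent
{\bf Step 1.} (\emph{The disc}).
Define a homomorphism of $W$-algebras
\[
\phi\colon W[t]\to R,\qquad \phi(t)=\pi+s(\sigma\pi-\pi).
\]
Since $u>0$ we have $i(\sigma)\ge2$, so $\phi(t)$ is the product of $\pi$ and a unit of $R$. Also,
\[
\phi(E)=\prod_{\tau\in\Gal(L/K)}\big((\pi-\tau\pi)+s(\sigma\pi-\pi)\big)
\]
is divisible by $\mu=\pi^a$, where $a=\sum_\tau\min\{i(\tau),i(\sigma)\}$. Write $u=\varphi(m)$. Then $i(\sigma)\ge m+1$, and \eqref{eq_herbrand} gives $v(\mu)\ge u+1$. Hence
\begin{equation}\label{eq_mu}
\mu=p^n\lambda,\qquad\text{where}\quad v(\lambda)>\frac1{p-1}.
\end{equation}
Set $S_j=W[t]/(E^j)$, so that $S_1=\OO_L$. Then $\phi$ induces compatible homomorphisms $S_j\to R/\mu^j$. The specialisation of $\phi$ at $s=0$ is the quotient map $W[t]\to\OO_L$. Its specialisation at $s=1$ is the quotient map followed by $\sigma$.

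\medskip\noindent
{\bf Step 2.} (\emph{Local liftings}).
Quasi-coherent sheaves on $\X$ have no second cohomology, since $\X$ is a projective curve over an affine base. By (L2), $\X$ lifts to a compatible system of log curves over the pairs $(S_j,t)$.

Let $\Sigma\subset\X_k$ be the finite set consisting of the nodes, the marked points, and the images of the nodes of $\Y_k$. Choose a finite cover of $\X$ by affine open sets $V_i$, such that each point of $\Sigma$ lies in only one of them. Their preimages $W_i\subseteq\Y$ are affine. By (L1) and (L3), each $W_i$ lifts to a compatible system of log curves over the $(S_j,t)$, together with compatible morphisms to the liftings of $V_i$. These morphisms are finite, because they are finite modulo a nilpotent ideal.

Now change base along $S_j\to R/\mu^j$ and pass to the limit over $j$. We obtain a $p$-adic formal log curve $\fX$ over $R$, an open cover $\{\fV_i\}$ of $\fX$, and finite morphisms of formal log curves
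\[
g_i\colon\fW_i\to\fV_i.
\]
By Step 1 they have the following properties.
\begin{enumerate}[(a)]
\item Modulo $\mu$, the $g_i$ are the restrictions of a single morphism, namely the base change of $\Y\to\X$ along $S_1\to R/\mu$.
\item At $s=0$ the $g_i$ are the restrictions of the $p$-adic completion of $\Y\to\X$. At $s=1$ they are the restrictions of that of $\Y^\sigma\to\X^\sigma$. These identifications are compatible with (a).
\end{enumerate}

\medskip\noindent
{\bf Step 3.} (\emph{Derivatives}).
By (a) and Lemma \ref{lem_derivative}(i), locally on $\fW_i$ there are functions $h$ and $h'$ with
\[
J(g_i)\,h=p^n+\mu h'=p^n(1+\lambda h').
\]
The last factor is a unit. Therefore
\begin{equation}\label{eq_divides}
J(g_i)\ \text{ divides }\ p^n\ \text{ on }\ \fW_i.
\end{equation}

For $i\ne j$ set $\fV_{ij}=\fV_i\cap\fV_j$ and $\fW_{ij}=g_i^{-1}(\fV_{ij})$. By the choice of the cover, these are smooth formal curves without marked points. By (a) and Lemma \ref{lem_derivative}, locally on $\fW_{ij}$ we have $J(g_i)\equiv\phi(t)^c\eta\pmod\mu$, where $\eta$ is a unit and $\pi^c$ divides $p^n$. Since $\phi(t)/\pi$ is a unit and $v(\mu)>n$, it follows that $J(g_i)$ is the product of $\pi^c$ and a unit. Thus $\fW_{ij}\to\fV_{ij}$ satisfies the hypothesis of Lemma \ref{lem_lifting}.

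\medskip\noindent
{\bf Step 4.} (\emph{Gluing}).
Property (a) identifies $\fW_{ji}$ with $\fW_{ij}$ over $\fV_{ij}$ modulo $\mu$. By \eqref{eq_mu} and Lemma \ref{lem_lifting} there is a unique $\fV_{ij}$-morphism
\[
\alpha_{ij}\colon\fW_{ji}\to\fW_{ij}
\]
which agrees with this identification modulo $\lambda$. Uniqueness gives $\alpha_{ij}\alpha_{ji}=\mathrm{id}$, and $\alpha_{ij}\alpha_{jl}=\alpha_{il}$ over triple intersections. So the $g_i$ glue to a finite morphism $\fY\to\fX$.

At $s=0$, property (b) gives an exact identification of $\fW_{ji}$ with $\fW_{ij}$ over $\fV_{ij}$. It agrees modulo $\lambda$ with the specialisation of $\alpha_{ij}$. By the uniqueness in Lemma \ref{lem_lifting}, now over $\OO_L$, the two are equal. Hence the fibre of $\fY\to\fX$ at $s=0$ is the completion of $\Y\to\X$. In the same way, its fibre at $s=1$ is the completion of $\Y^\sigma\to\X^\sigma$.

\medskip\noindent
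{\bf Step 5.} (\emph{Algebraisation}).
The reduction of $\fX$ modulo $\pi$ is $\X_k\times\mathbb A^1_k$. An ample line bundle on it lifts to $\fX$, again because second cohomology vanishes. By Grothendieck's existence theorem \cite[5.1.4, 5.4.5]{EGA}, $\fY\to\fX$ is the completion of a finite morphism $g\colon\widetilde Y\to\widetilde X$ of projective $R$-schemes. Its fibres at $s=0$ and $s=1$ are $\Y\to\X$ and $\Y^\sigma\to\X^\sigma$. The marked divisor of $\fX$ gives three disjoint sections of $\widetilde X$. Let $\mathcal I$ be the ideal sheaf of their union.

All closed points of $\widetilde X$ and $\widetilde Y$ lie in characteristic $p$. So flatness, and the vanishing of a coherent sheaf, can be checked on the completions. The charts in Definition \ref{def_log_curve} show that $\widetilde X$ and $\widetilde Y$ are flat families of nodal curves, and that their non-smooth loci are annihilated by a power of $\phi(t)$. Therefore $\widetilde X_T$ and $\widetilde Y_T$ are smooth curves over $T$. The fibres of $\widetilde X$ are connected of arithmetic genus zero, since this is so for $\X_k$. Hence there is a unique isomorphism $\widetilde X_T\cong\PP^1_T$ which takes the three sections to $0,1,\infty$. At $s=0$ and $s=1$ it is the given identification with $\PP^1_L$, since an automorphism of $\PP^1$ fixing three points is trivial.

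It remains to show that $g$ is \'etale over $U\times T$. The charts show that, for large $N$, the cokernel of $\Omega_{\fV_i/R}\to\omega_{\fV_i}$ is annihilated by $p^N\mathcal I$, and the kernel of $\Omega_{\fW_i/R}\to\omega_{\fW_i}$ is annihilated by $p^N$. By \eqref{eq_divides}, the cokernel of $g_i^*\omega_{\fV_i}\to\omega_{\fW_i}$ is annihilated by $p^n$. Together these show that $p^{2N+n}\mathcal I$ annihilates
\[
\Omega_{\fW_i/\fV_i}=\operatorname{coker}\big(g_i^*\Omega_{\fV_i/R}\to\Omega_{\fW_i/R}\big).
\]
Hence it annihilates $\Omega_{\widetilde Y/\widetilde X}$, and $g$ is unramified over $U\times T$. An unramified morphism between smooth curves over $T$ is \'etale.
\end{proof}

Theorem \ref{thm_local}, which we state again, is now immediate.

\begin{thm}\label{thm_local_in_sec}
Let $p\le d$ be a prime, and define $n$ by $p^n\le d<p^{n+1}$. The ramification groups of $M_d/\QQ$ above $p$, in the upper numbering, are trivial in all indices $u>n-1+1/(p-1)$.
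\end{thm}

\begin{proof}
Let $\sigma\in\Gal(\overline K/K)^u$, and let $f$ be a Belyi map of degree at most $d$. Choose a model of $f$ over some $\OO_L$ by Proposition \ref{prop_model}. The image of $\sigma$ in $\Gal(L/K)$ lies in $\Gal(L/K)^u$. Proposition \ref{prop_family} and Lemma \ref{lem_constant} show that $f^\sigma\cong f$. Thus $\sigma$ acts trivially on every such $M(f)$, and hence on $M_d$.
\end{proof}

\section{The root discriminant}\label{sec_rd}

For the lower bound in Theorem \ref{thm_rd} we need Belyi maps of degree $p$ whose fields of moduli are highly ramified at $p$. Plane trees of diameter four provide them. The arithmetic of trees of prime degree was studied by Zapponi \cite{Z1}, and we include a direct proof of the case we need.

\begin{lem}\label{lem_trees}
Let $r\ge2$ and let $p\ge r(r+1)/2$ be a prime. The ramification index of $p$ in $M_p$ is divisible by $r-1$.
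\end{lem}

\begin{proof}
Write $p=a_1+\dots+a_r$ with distinct positive integers $a_i$. Take a bicoloured plane tree with a white vertex of valency $r$, whose black neighbours have valencies $a_1,\dots,a_r$, and whose other vertices are white leaves. It has $p$ edges. By the correspondence between plane trees and polynomial Belyi maps \cite[Ch.~2]{LZ}, there is a Belyi map
\[
f(x)=c\prod_{i=1}^r(x-x_i)^{a_i}
\]
over $\overline\QQ$, with the $x_i$ distinct and non-zero, such that the only multiple root of $f-1$ is a root of order $r$ at $0$. An isomorphism between $f$ and a conjugate $f^\sigma$ fixes $0$ and $\infty$, and it takes $x_i$ to $\sigma x_i$ because the $a_i$ are distinct. So all the ratios $x_i/x_j$ lie in $M(f)$. After rescaling $x$, we may assume that $x_i\in M(f)$ for all $i$ and that $\min_iv(x_i)=0$.

The numerator of $f'/f$ has degree $r-1$ and leading coefficient $p$, and it vanishes to order $r-1$ at $0$. Thus
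\begin{equation}\label{eq_tree}
\sum_{i=1}^r\frac{a_i}{x-x_i}=\frac{p\,x^{r-1}}{\prod_i(x-x_i)}.
\end{equation}
The right hand side reduces to zero in $k(x)$. No non-empty proper subsum of the $a_i$ is divisible by $p$, so all the $x_i$ have the same reduction. In particular they are units.

Let $\lambda$ be a difference $x_j-x_1$ of least valuation, and substitute $x=x_1+\lambda y$ and $x_i=x_1+\lambda y_i$ in \eqref{eq_tree}. This gives
\[
\sum_{i=1}^r\frac{a_i}{y-y_i}=\frac p{\lambda^{r-1}}\cdot\frac{(x_1+\lambda y)^{r-1}}{\prod_i(y-y_i)}.
\]
The $y_i$ are integral, with $y_1=0$ and $y_j=1$. So the left hand side has non-zero reduction in $k(y)$, by the same remark on subsums. The last fraction also has non-zero reduction, since $x_1$ is a unit. Hence $v(\lambda)=1/(r-1)$. As $\lambda\in M_p$, the lemma follows.
\end{proof}

We can now prove Theorem \ref{thm_rd}.

\begin{thm}\label{thm_rd_in_sec}
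For every $d\ge2$ we have $\rd(M_d)\le\Lambda(d)\prod_{p\le d}p^{1/(p-1)}$. Furthermore, $\log\rd(M_d)=\log\Lambda(d)+O(\sqrt d)$, and $\rd(M_d)^{1/d}\to e$.
\end{thm}

\begin{proof}
Let $c_p$ be the exponent of $p$ in $\rd(M_d)$. If $p>d$, then $p$ does not divide the order of any of the monodromy groups involved, and $c_p=0$ by Beckmann's theorem \cite{Be}. If $p\le d$, then Theorem \ref{thm_local_in_sec} and \eqref{eq_different} give
\[
c_p\le\lfloor\log_pd\rfloor+\frac1{p-1}.
\]
Since $\Lambda(d)=\prod_{p\le d}p^{\lfloor\log_pd\rfloor}$, this proves the inequality. By Mertens' estimate it implies that $\log\rd(M_d)\le\log\Lambda(d)+O(\log d)$.

For the lower bound let $3\le p\le d$, and apply Lemma \ref{lem_trees} with the largest permitted $r$. It shows that the ramification index $e_p$ of $p$ in $M_d$ is at least a positive absolute constant times $\sqrt p$. By \eqref{eq_different} we have $c_p\ge1-1/e_p$. Therefore
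\[
\log\rd(M_d)\ \ge\ \sum_{p\le d}\log p-O\Big(\sum_{p\le d}\frac{\log p}{\sqrt p}\Big).
\]
By Chebyshev's estimates the second sum is $O(\sqrt d)$, and the first is $\log\Lambda(d)+O(\sqrt d)$. Finally, $\log\Lambda(d)\sim d$ by the prime number theorem.
\end{proof}

\section{The Belyi degree of a number field}\label{sec_belyi_degree}

The lower bound in Section \ref{sec_rd} used a different Belyi map for each prime. Here we show that a single Belyi map can already have exponentially large root discriminant. The maps belong to the classical family of trees attached to Jacobi polynomials \cite[Ch.~2]{LZ}, and we use Newton polygons in the manner of \cite{Co}.

\begin{lem}\label{lem_single}
For every $N\ge3$ there is a polynomial Belyi map $f_N$ of degree $2N+1$, such that
\[
\log\rd(M(f_N))\ge\big(\tfrac12+o(1)\big)N\qquad\text{as }N\to\infty.
\]
\end{lem}

\begin{proof}
Define polynomials $h_m(y)$ by $(1-yx)^{-N}(1-x)^{-2}=\sum_{m\ge0}h_m(y)x^m$. Then
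\[
h_N(y)=\sum_{i=0}^N\binom{N+i-1}{i}(N+1-i)\,y^i.
\]
Let $y$ be a root of $h_N$. The coefficients of $h_N$ are positive, so $y\ne0,1$. Set
\[
f(x)=(1-yx)^N(1-x)^2\sum_{m=0}^{N-1}h_m(y)x^m.
\]
Then $f\equiv1\pmod{x^{N+1}}$ and $f(1)=0$. So $f'$ is a non-zero polynomial of degree at most $2N$, and it is divisible by $x^N(1-yx)^{N-1}(1-x)$. It follows that $f$ has degree $2N+1$ and that its finite critical points are $0$, $1/y$ and $1$, with critical values $1$, $0$ and $0$. Hence $f$ is a Belyi map. The ramification indices at these points are $N+1$, $N$ and $2$, which are distinct. An isomorphism between $f$ and $f^\sigma$ must therefore fix $0$, $1$ and $\infty$, and take $1/y$ to $1/\sigma y$. Thus $M(f)=\QQ(y)$.

Let $p$ be a prime with $N+1<p<2N$. The coefficient of $y^i$ in $h_N$ has $p$-adic valuation $0$ if $i\le p-N$, and $1$ if $i>p-N$. So the Newton polygon of $h_N$ has a side of length $2N-p$ and height $1$. Consequently $h_N$ has an irreducible factor over $\QQ_p$ which defines a totally ramified extension of degree $2N-p$. The discriminant of that extension is divisible by $p^{2N-p-1}$.

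Let $F_1,\dots,F_l$ be the number fields defined by the irreducible factors of $h_N$ over $\QQ$, listed with multiplicity. Their degrees add up to $N$. By the previous paragraph and the prime number theorem,
\[
\sum_{j=1}^l[F_j:\QQ]\log\rd(F_j)\ \ge\sum_{N+1<p<2N}(2N-p-1)\log p=\big(\tfrac12+o(1)\big)N^2 .
\]
Choose $y$ so that $\QQ(y)$ has the largest root discriminant among the $F_j$, and let $f_N$ be the corresponding map.
\end{proof}

We conclude with the proofs of Theorem \ref{thm_belyi_degree} and Proposition \ref{prop_cyclotomic}.

\begin{thm}\label{thm_belyi_degree_in_sec}
The limit inferior of $\deg_B(F)/\log\rd(F)$ as $\rd(F)\to\infty$ lies between $1$ and $4$.
\end{thm}

\begin{proof}
If $\deg_B(F)=d$, then $F\subseteq M_d$, and so $\rd(F)\le\rd(M_d)$. In particular $d\to\infty$ as $\rd(F)\to\infty$, and the lower bound follows from Theorem \ref{thm_rd_in_sec}. The fields $M(f_N)$ of Lemma \ref{lem_single} give the upper bound.
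\end{proof}

\begin{prop}\label{prop_cyclotomic_in_sec}
Let $p$ be an odd prime and let $n\ge2$. Then $p^n\le\deg_B(\QQ(\zeta_{p^n}))\le2p^n$.
\end{prop}

\begin{proof}
Write $\zeta=\zeta_{p^n}$, and suppose that $\zeta\in M_d$. Then $p$ ramifies in $M_d$, so $p\le d$. The ramification group of $\QQ(\zeta)/\QQ$ above $p$ with upper index $n-1$ is non-trivial \cite[Ch.~IV, \S4]{Se}. Theorem \ref{thm_local_in_sec} gives $n\le\lfloor\log_pd\rfloor+1/(p-1)$. Since $p$ is odd, $d\ge p^n$.

For the upper bound, let $Y$ be the smooth projective curve
\[
y^2=(z-1)(z-\zeta)(z-\zeta^p),
\]
and let $f=z^{p^n}$. This is a Belyi map of degree $2p^n$, defined over $\QQ(\zeta)$. Suppose that $f^\sigma\cong f$, where $\sigma\zeta=\zeta^a$. An isomorphism preserves $z^{p^n}$, so it multiplies $z$ by some $\zeta^b$. Comparing the branch points of $z$, we obtain an equality
\[
\{0,\ a,\ ap\}=\{b,\ b+1,\ b+p\}
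\]
of subsets of $\ZZ/p^n$. On each side exactly one element is alone in its class modulo $p$, so $a=b+1$. If $b\neq0$, then $b=ap$ and $b+p=0$. These equations give $p(2-p)=0$ in $\ZZ/p^n$, which is false. Hence $b=0$ and $a=1$, and so $M(f)=\QQ(\zeta)$.
\end{proof}

\end{document}
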